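# On the NP-completeness of the homogeneous Nullstellensatz over the real and complex numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deciding whether a system of polynomial equations has a solution is NP-complete in the Blum–Shub–Smale model. Shub asked in 1993 whether this remains true for nontrivial solutions of homogeneous systems. We show that it does not, over either $\mathbb C$ or $\mathbb R$, under any one of three standard hypotheses: the $\tau$-conjecture, the ultimate hardness of factorials, or the average-case hardness of factoring. The homogeneous problem is then NP-intermediate. More generally, no topologically closed problem is NP-hard, even under randomized reductions that make $N^{1-\delta}$ parallel queries on inputs of length $N$. This also answers a question recorded by Basu and Zell on compact real NP, and it applies to testing nonnegativity of polynomials. The core of the proof is unconditional: a reduction to a closed problem yields small circuits for an annihilator of every explicit polynomial map that has one. On the positive side, we prove unconditionally that homogeneous quadratic systems are complete for Isik's class of projective NP varieties.

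## 1. Introduction

Let $K$ be $\mathbb R$ or $\mathbb C$. The *Hilbert Nullstellensatz problem* $\mathrm{HN}_K$ asks whether given quadratic polynomials over $K$ have a common zero in $K^n$. Its homogeneous counterpart $\mathrm{H^2N}_K$ asks whether given quadratic forms $f_1,\dots,f_k$ admit a solution of
$$f_1(x)=\dots=f_k(x)=0,\qquad x\in K^n\setminus\{0\}.\tag{1.1}$$
For $K=\mathbb C$ and $k=n$, this is the vanishing of the resultant. For $K=\mathbb R$, it is equivalent to the failure of positive definiteness of $\sum_i f_i^2$. We study these problems in the Blum–Shub–Smale (BSS) model, where inputs are vectors over $K$ and arithmetic operations and tests have unit cost.

**Theorem 1.1 (Blum, Shub, and Smale [7, 8]).** *$\mathrm{HN}_K$ is $\mathrm{NP}_K$-complete under polynomial-time many-one reductions.*

Shub [19] asked whether $\mathrm{H^2N}_{\mathbb C}$ is complete as well. Isik [11] describes this as a long-standing open problem. Basu and Zell [5] say the same of the real question, namely whether any problem in the compact version of $\mathrm{NP}_{\mathbb R}$ is $\mathrm{NP}_{\mathbb R}$-complete.

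Several results suggest a positive answer. For integer coefficients written in binary, vanishing of the resultant is NP-hard [9]. In that setting, real solutions can be confined to a ball of computable radius, and many closed or open real problems become as hard as general feasibility or its complement [6, 18]. Given such a radius, slack variables and homogenization turn feasibility into a question about definiteness of a form, as shown by Ahmadi and Hall [1]. Affine complex systems can also be decided from *values* of resultants [3].

In the other direction, the yes-instances of (1.1) form a closed set and those of $\mathrm{HN}_K$ do not. Topological distinctions of this kind separate restricted machine models from $\mathrm{NP}_{\mathbb R}$ [10]. They do not settle Shub's question, because a reduction may branch and so need not be continuous. The non-completeness results that we know of for natural problems, such as Meer's for quadratic programming [17], restrict the reductions.

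A negative answer must rest on a hardness assumption, since every nontrivial problem in $\mathrm{NP}_K$ is complete if $\mathrm P_K=\mathrm{NP}_K$. Let $\tau(f)$ be the least size of a circuit that builds $f$ from the variables and $1$ using $+,-,\times$. Any one of the following hypotheses will suffice.

- **(H1)** *The $\tau$-conjecture.* For some $c$, every nonzero $f\in\mathbb Z[t]$ has at most $(1+\tau(f))^c$ integer zeros.
- **(H2)** *Factorials are ultimately hard.* There are no nonzero integers $m_k$ with $\tau(m_k\,k!)=(\log k)^{O(1)}$.
- **(H3)** *Factoring is hard on average.* Let $p,p'$ be independent uniformly random primes not exceeding $2^b$. For every family of Boolean circuits of size $b^{O(1)}$, the probability of factoring $pp'$ tends to $0$.

**Theorem 1.2 (Shub and Smale [20]).** *Each of (H1) and (H2) implies $\mathrm P_{\mathbb C}\neq \mathrm{NP}_{\mathbb C}$.*

In this paper, we show that each of (H1)–(H3) implies that *no closed problem is $\mathrm{NP}_K$-hard*. This answers both questions above in the negative. It also makes $\mathrm{H^2N}_K$ a natural problem that is neither in $\mathrm P_K$ nor $\mathrm{NP}_K$-complete. Over $\mathbb C$, problems of this kind had been obtained by diagonalization [16].

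For reductions of polynomial degree, our negative answer needs no hypothesis. We also identify a class for which (1.1) is complete. Isik [11] introduced the class $\mathrm{NP}_{\rm proj}$, constructed a complete family from universal circuits, and left the case of quadrics open. We show that quadrics suffice.

Our results cover many-one reductions, for which completeness is defined in the BSS model, and a considerably larger class. They do not cover arbitrary Turing reductions.

### 1.1. Outline of the paper

Section 2 converts a reduction to a closed problem into small annihilators (Theorem 2.1). Section 3 derives the non-completeness results (Theorem 3.1 and Corollaries 3.3 and 3.4). Section 4 proves completeness for projective NP (Theorem 4.1 and Corollary 4.2). Section 5 lists two remaining questions.

### 1.2. Notation and basic definitions

We follow [7] for machines over $K$. A machine has finitely many built-in constants, and it branches on equality over $\mathbb C$ and on sign over $\mathbb R$. Each division is preceded by a test of the divisor.

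A language $C\subseteq\bigcup_N K^N$ is *closed* if every $C\cap K^N$ is closed in the Euclidean topology. By compactness of the unit sphere, $\mathrm{H^2N}_K$ is closed. The same is true for forms of any degree, given densely or by circuits.

A *$q$-query reduction* from $L$ to $C$ is a polynomial-time machine that may toss fair coins. On an input of length $N$, it writes at most $q(N)$ queries, learns which of them lie in $C$, continues without further queries, and decides membership in $L$ with error probability at most $1/3$. By adding a clock, we assume that the time bound also holds when the answers are false.

We say that $C$ is *$\mathrm{NP}_K$-hard with few queries* if every $L\in\mathrm{NP}_K$ has an $N^{1-\delta}$-query reduction to $C$ for some $\delta=\delta(L)\in(0,1)$. This includes many-one hardness. It also includes hardness with $(1-\delta)\log_2N$ adaptive queries, since all possible queries can then be asked at once. The notion is unchanged if $C$ is replaced by its complement.

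Circuits in Sections 2 and 3 are division-free. Their size counts inputs, gates, and outputs. A circuit is *constant-free* if its only constant is $1$. A circuit of size $S$ computes polynomials of degree at most $2^S$. An integer $E$ satisfies $|E|\le 2^{2^{\tau(E)}}$, and $\tau(E)=O(S)$ if $|E|\le2^S$.

An *annihilator* of a polynomial map $G:K^r\to K^\ell$ with integer coefficients is a nonzero $P\in\mathbb Z[z_1,\dots,z_\ell]$ with $P\circ G=0$. One exists whenever $r<\ell$.

## 2. Constructing annihilators from reductions to closed problems

**Theorem 2.1.** *Suppose that some closed language is $\mathrm{NP}_K$-hard with few queries. Then there is a constant $c$ with the following property. If a map $G$ is computed by a constant-free circuit of size $S\ge2$ and has an annihilator, then it has an annihilator $P$ with $\tau(P)\le S^c$.*

The idea is to add slack variables to the equation $z=G(\xi)$ and to make the answer depend on which slacks vanish. A reduction to a closed set must then branch at the points where the slacks are zero, and the polynomial on which it branches yields an annihilator.

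Following computation paths and eliminating constants are standard techniques from [7, 20]. Counting changes of answer along a chain is familiar from the difference hierarchy [13]. We record the two facts that we need.

**Lemma 2.2.** *Let $\mathcal M$ be a $q$-query reduction. Consider inputs of length $N$ in which some coordinates are fixed bits and the others form a vector $z$. There is a finite set $\mathcal T$ of nonzero polynomials in $z$, each computed by a circuit of size $N^{O(1)}$ from $z$, $1$, and the constants of $\mathcal M$, with the following property.*

*If no member of $\mathcal T$ vanishes at $z^*$, then on some neighborhood of $z^*$ and for every coin string, the number and lengths of the queries are constant, the queries depend continuously on $z$, and the decision depends only on the answers received.*

*Proof.* Along a computation path, represent each register by a formal fraction $U/W$, updated by the rules of arithmetic without cancellation. Both $U$ and $W$ have circuits of size $N^{O(1)}$. Since divisors are tested, $W(z)\ne0$ for every $z$ that follows the path.

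Let $\mathcal T$ consist of the nonzero numerators of tested registers, over all paths followed by some input with some coins and some answers, true or false. There are finitely many such paths.

Fix the coins and the answers, and follow the path of $z^*$. At each test, either $U$ is the zero polynomial or $U(z^*)W(z^*)\neq0$. In both cases the outcome is the same for all $z$ near $z^*$. Nearby inputs thus follow the same path, along which all registers are continuous. Intersecting these finitely many neighborhoods proves the lemma. ∎

**Lemma 2.3.** *Fix a finite set of constants in $K$. Let $G$ have a constant-free circuit of size at most $S$, and let $k\le S$. Let $T(z_1,\dots,z_k,v)$ be a nonzero polynomial in blocks of variables, computed from the variables, $1$, and the fixed constants by a circuit of size at most $S$. If*
$$T(G(\xi_1),\dots,G(\xi_k),v)=0$$
*identically, then $G$ has an annihilator $P$ with $\tau(P)=S^{O(1)}$.*

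*Proof.* We first remove the constants. They generate a field $\mathbb Q(\omega)(\alpha)$, where $\omega$ is a tuple of algebraically independent elements and $\alpha$ is algebraic over $\mathbb Q(\omega)$, say of degree $D$. After scaling $\alpha$, its minimal polynomial has coefficients in $\mathbb Z[\omega]$. For some nonzero $\Delta\in\mathbb Z[\omega]$, all the constants lie in $\Delta^{-1}\mathbb Z[\omega][\alpha]$.

Simulate the circuit with fractions whose denominators are powers of $\Delta$, and write the numerators in the basis $1,\alpha,\dots,\alpha^{D-1}$. Each gate costs $O(1)$ operations. We obtain
$$\Delta^eT=\sum_{i<D}T_i\,\alpha^i,\qquad T_i\in\mathbb Z[\omega,z_1,\dots,z_k,v],\qquad \tau(T_i)=O(S),$$
where $\omega$ is now regarded as a tuple of variables. Some $T_i$ is nonzero. Since $G$ has integer coefficients and the powers of $\alpha$ are independent over $\mathbb Q(\omega)$, this $T_i$ also vanishes under the substitution $z_j=G(\xi_j)$, $j=1,\dots,k$.

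Now make these substitutions one at a time. Let the $j$-th be the first that produces the zero polynomial, and let $F\ne0$ be the polynomial just before it. Then $F$ has a constant-free circuit of size $S'=O(S^2)$.

View $F$ as a polynomial in the block $z_j$ and choose a nonzero coefficient. It has degree at most $2^{S'}$, so it is nonzero at some point with coordinates in $\{0,\dots,2^{S'}\}$. Fixing all variables outside $z_j$ at this point gives an annihilator with a circuit of size $O(S'^2)$. ∎

*Proof of Theorem 2.1.* We define a language $L$. An input consists of the binary description of a constant-free circuit for a map $G:K^r\to K^\ell$, an integer $m$ in unary, and vectors $z_j,z_j',v_j,v_j'\in K^\ell$ for $j=1,\dots,m$. It belongs to $L$ if there are $\xi_j,\xi'_j\in K^r$ and a vector $s\in K^m$ *with an odd number of nonzero entries* such that
$$z_j=G(\xi_j)+s_jv_j,\qquad z_j'=G(\xi_j')+s_jv_j',\qquad j=1,\dots,m.\tag{2.1}$$
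Clearly $L\in\mathrm{NP}_K$. Let $\mathcal M$ be an $N^{1-\delta}$-query reduction from $L$ to a closed language $C$.

Fix $G$ as in the theorem. For $m\ge S$, the input length satisfies $N\le c_1mS$, where $c_1\ge1$ is an absolute constant. Take $m=\lceil(3c_1S)^{1/\delta}\rceil$. Then $N=S^{O(1)}$, and the number of queries is at most
$$q:=N^{1-\delta}<c_1S\,m^{1-\delta}\le m/3.\tag{2.2}$$
Let $\mathcal T$ be given by Lemma 2.2, with the descriptions of $G$ and $m$ fixed.

*Step 1: the slacks are unique for a dense set of parameters.* Put
$$\Lambda(\xi,v)=\{\lambda\in K: G(\xi)+\lambda v\in G(K^r)\}.$$
This set contains $0$. Call $(\xi,\xi',v,v')$ *rigid* if $\Lambda(\xi,v)\cap\Lambda(\xi',v')=\{0\}$.

Take any annihilator $P_0$ of $G$. If its top-degree homogeneous part is nonzero at $v$, then $\lambda\mapsto P_0(G(\xi)+\lambda v)$ is a nonzero polynomial, so $\Lambda(\xi,v)$ is finite. Suppose that this holds for both $v$ and $v'$, which is a dense condition. Since $\Lambda(\xi',\kappa v')=\kappa^{-1}\Lambda(\xi',v')$, the tuple $(\xi,\xi',v,\kappa v')$ is rigid for all but finitely many $\kappa\ne0$. Letting $\kappa\to1$ shows that rigid tuples are dense.

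Let $\theta=(\xi_j,\xi_j',v_j,v_j')_{j\le m}$ consist of $m$ rigid tuples. For $s\in K^m$, let $\Phi(\theta,s)$ be the input defined by (2.1). If $\tilde s$ is the slack vector of any solution of (2.1) for this input, then
$$s_j-\tilde s_j\in\Lambda(\xi_j,v_j)\cap\Lambda(\xi'_j,v'_j)=\{0\}.$$
Consequently,
$$\Phi(\theta,s)\in L\iff s\text{ has an odd number of nonzero entries.}\tag{2.3}$$

*Step 2: some member of $\mathcal T$ vanishes at $\Phi(\theta,0)$.* Suppose not. Then the conclusion of Lemma 2.2 holds on the inputs $\Phi(\theta,s)$ for all $s$ in an open neighborhood $\Omega$ of $0$.

For a coin string $\rho$, let $Y_\rho(s)$ be the set of indices of the queries that lie in $C$. The queries are continuous and $C$ is closed, so a query outside $C$ stays outside under small perturbations. Each $s\in\Omega$ therefore has a neighborhood in which $Y_\rho(s')\subseteq Y_\rho(s)$ for all of the finitely many $\rho$.

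Starting from $s^0=0$, obtain $s^j\in\Omega$ from $s^{j-1}$ by giving the $j$-th entry a sufficiently small nonzero value. Then
$$Y_\rho(s^0)\supseteq Y_\rho(s^1)\supseteq\dots\supseteq Y_\rho(s^m)\qquad\text{for every }\rho.$$
At most $q$ of these inclusions are strict.

By (2.3), the correct answers at $s^{j-1}$ and $s^j$ differ. With probability at least $1/3$ over $\rho$, the machine is correct at both points. Its two decisions then differ, which forces $Y_\rho(s^{j-1})\ne Y_\rho(s^j)$. The expected number of strict inclusions is thus at least $m/3$. This contradicts (2.2).

*Step 3: extracting the annihilator.* The polynomial $\prod_{T\in\mathcal T}T(\Phi(\theta,0))$ vanishes on a dense set of $\theta$, so it is zero. Hence one $T\in\mathcal T$ satisfies
$$T\big((G(\xi_j),G(\xi_j'),v_j,v_j')_{j\le m}\big)=0$$
identically. This $T$ is nonzero and has a circuit of size $S^{O(1)}$. Lemma 2.3, with $k=2m$, completes the proof. ∎

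**Remark 2.4.** Consider the map that sends quadratic forms $f_1,\dots,f_n$ in $X_1,\dots,X_n$ and a point $x=(1,x_2,\dots,x_n)$ to the system $(f_i-f_i(x)X_1^2)_{i\le n}$. Its complex image is dense in the resultant hypersurface. Theorem 2.1 thus shows that $\mathrm{H^2N}_K$ can be complete only if the resultant has nonzero multiples with polynomial-size circuits.

More generally, completeness would rule out cryptographic hitting set generators, in the sense discussed in [2], that are constant-free and fool polynomial-size circuits of unrestricted degree.

## 3. Non-completeness of the homogeneous Nullstellensatz and of other closed problems

### 3.1. The main theorem

**Theorem 3.1.** *Let $K$ be $\mathbb R$ or $\mathbb C$, and assume one of (H1), (H2), (H3). Then no closed language is $\mathrm{NP}_K$-hard with few queries. Moreover, $\mathrm{H^2N}_K$ is neither $\mathrm{NP}_K$-complete nor in $\mathrm P_K$.*

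We apply Theorem 2.1 to the maps
$$\Gamma_n(y)=(y_1^2,\dots,y_n^2,\;y_1+\dots+y_n).$$
Maps of this type appear in Kayal's work on annihilators [12]. The connection between many roots and factoring that we use below is due to Lipton [15].

**Lemma 3.2.** *If the maps $\Gamma_n$ have annihilators $P_n$ with $\tau(P_n)=n^{O(1)}$, then (H1), (H2), and (H3) all fail.*

*Proof.* The polynomial $B(y,t)=P_n(y_1^2,\dots,y_n^2,t)$ is nonzero. It has a constant-free circuit of size at most $S=n^{O(1)}$, and we take $S\ge2n$. Changing the signs of the $y_i$ gives
$$B(y,\epsilon\cdot y)=0\qquad\text{for all }\epsilon\in\{\pm1\}^n.\tag{3.1}$$

*Failure of (H1).* Multiply a nonzero coefficient of $B$, viewed as a polynomial in $t$, by all the linear forms $(\epsilon-\epsilon')\cdot y$ with $\epsilon\ne\epsilon'$. The product is nonzero and has degree at most $2^{S+1}$. It is therefore nonzero at some $y\in\{0,\dots,2^{S+1}\}^n$. For this $y$, the polynomial $B(y,t)\in\mathbb Z[t]$ is nonzero, has at least $2^n$ integer zeros, and has a circuit of size $n^{O(1)}$.

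*Failure of (H2).* Given $k\ge3$, take $n=2\lceil\log_2k\rceil+2$ and $R=4(n+1)k^22^S$. Choose $(y,t)$ uniformly from $\{0,\dots,R-1\}^{n+1}$.

Let $p\le k$ be an odd prime. For $(y,t)$ uniform modulo $p$, the $2^n$ events $t\equiv\epsilon\cdot y$ each have probability $1/p$. They are pairwise independent, because the vectors $(-\epsilon,1)$ are pairwise linearly independent modulo $p$. By Chebyshev's inequality, the probability that none of them occurs is at most $p/2^n$.

Our actual distribution modulo $p$ is within total variation distance $(n+1)p/R$ of uniform. By the Schwartz–Zippel lemma, $B(y,t)=0$ has probability at most $2^S/R$. Since
$$\frac{k^2}{2^n}+\frac{(n+1)k^2}{R}+\frac{2^S}{R}<1,$$
some $(y,t)$ has $B(y,t)\neq0$ and satisfies one of the congruences for every odd prime $p\le k$.

By (3.1), the nonzero integer $E_k=2B(y,t)$ is divisible by all primes up to $k$. Also $\tau(E_k)=(\log k)^{O(1)}$. Every prime occurs in $k!$ with exponent at most $k$, so squaring $E_k$ a total of $\lceil\log_2k\rceil$ times gives a nonzero multiple of $k!$.

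*Failure of (H3).* Let $E=E_{2^h}$ and $S'=\tau(E)=h^{O(1)}$. Then $E$ has at most $2^{S'}$ prime factors. Let $\phi(b)$ be the fraction of the primes up to $2^b$ that divide $E$, so that $\phi(h)=1$.

Let $b$ be the least integer above $h$ with $\phi(b)<1/2$. It exists because $E$ has finitely many prime factors. Chebyshev's estimates for the prime counting function give $\pi(2^b)\le c_2\,\pi(2^{b-1})$ with an absolute constant $c_2$. Hence $\phi(b)\ge1/(2c_2)$.

Exactly one of two random primes $p,p'\le 2^b$ divides $E$ with probability
$$2\phi(b)(1-\phi(b))\ge 1/(2c_2).$$
In that event, evaluating the circuit for $E$ modulo $pp'$ and taking a gcd factors $pp'$. Since $h<b$, this procedure has Boolean circuits of size $b^{O(1)}$. Letting $h$ grow gives infinitely many such $b$. ∎

*Proof of Theorem 3.1.* The map $\Gamma_n$ has a circuit of size $O(n)$ and more outputs than inputs. The first assertion therefore follows from Theorem 2.1 and Lemma 3.2. Since $\mathrm{H^2N}_K$ is closed, it is not complete.

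Suppose that $\mathrm{H^2N}_K\in\mathrm P_K$. The system
$$y_i^2=a_iy_0^2\quad(i=1,\dots,n),\qquad y_0(y_1+\dots+y_n-ty_0)=0$$
has a nontrivial solution exactly when $(a,t)\in\Gamma_n(K^n)$, because $y_0=0$ forces $y=0$. So a polynomial-time machine decides membership in this image.

For fixed $a$, only finitely many $t$ are accepted. The decision is thus not locally constant at any point $\Gamma_n(y)$. By Lemma 2.2 with no queries, each such point is a zero of a member of $\mathcal T$. Hence $T\circ\Gamma_n=0$ for some $T\in\mathcal T$. Lemmas 2.3 and 3.2 now contradict each of (H1)–(H3). ∎

### 3.2. Consequences for polynomial optimization

By *bounded feasibility* we mean the problem of deciding whether given quadratic inequalities $g_i(x)\ge0$ have a solution with $\|x\|^2\le R^2$, where $R$ is part of the input.

**Corollary 3.3.** *Assume one of (H1), (H2), (H3).*

1. *Bounded feasibility, the existence of a nontrivial real zero of a quartic form, and $\mathrm{H^2N}_{\mathbb R}$ are many-one equivalent. They are neither in $\mathrm P_{\mathbb R}$ nor $\mathrm{NP}_{\mathbb R}$-complete.*
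2. *Nonnegativity of quartic polynomials is not $\mathrm{coNP}_{\mathbb R}$-complete, and feasibility of systems of strict polynomial inequalities is not $\mathrm{NP}_{\mathbb R}$-complete.*
3. *No language in the compact polynomial hierarchy of Basu and Zell [5] is $\mathrm{NP}_{\mathbb R}$-hard.*

*Proof.* For the first item, we use a quadratic version of the construction of Ahmadi and Hall [1]. Let $\hat g_i(x,y)$ be the homogenization of $g_i$ to degree two, and consider
$$\hat g_i(x,y)=s_i^2\quad\text{for all }i,\qquad \|x\|^2+s_0^2=R^2y^2.$$
If $y=0$, all variables vanish. Solutions with $y\neq0$ can be scaled to $y=1$, and these exist exactly when the bounded system is feasible. Conversely, (1.1) becomes a bounded system once we require $\|x\|^2=1$.

Summing squares turns (1.1) into a single quartic form. A quartic form is turned back into quadratic forms in Step 3 of the proof of Theorem 4.1. The first item now follows from Theorem 3.1.

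For the second item, the nonnegative polynomials form a closed set, and the feasible strict systems form an open one. Either completeness statement would make a closed language $\mathrm{NP}_{\mathbb R}$-hard with one query. For the third item, all languages in that hierarchy are closed. ∎

Thus, under any of these hypotheses, no polynomial-time real-number reduction from feasibility to definiteness can dispense with the radius.

### 3.3. An unconditional result for reductions of small degree

**Corollary 3.4.** *Let $L\in\mathrm{NP}_K$ be the language defined by (2.1). For infinitely many $N$, any given $N^{1-\delta}$-query reduction from $L$ to a closed language branches on a rational function of the input whose reduced numerator has degree $2^{N^{\Omega(1)}}$. In particular, $\mathrm{H^2N}_K$ is not $\mathrm{NP}_K$-complete under reductions of polynomial degree, such as those of Koiran's weak model [14].*

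*Proof.* At inputs that follow a given path, the formal and the reduced numerator of a register vanish simultaneously. The property in Lemma 2.2 therefore also holds for the set of reduced numerators.

Run the proof of Theorem 2.1 with this set and $G=\Gamma_n$, so that $N=n^{O(1)}$. Let $T$ be the polynomial found in Step 3. Substituting one block at a time as in Lemma 2.3, but keeping the constants, gives a nonzero $P\in K[a,t]$ with $P\circ\Gamma_n=0$ and $\deg P\le\deg T$.

For generic $y$, the polynomial $P(y_1^2,\dots,y_n^2,t)$ is nonzero and has the $2^n$ distinct roots $\epsilon\cdot y$. Hence $\deg T\ge2^n$. ∎

## 4. Completeness of homogeneous quadratic systems for projective NP

We now show that (1.1) captures projective feasibility in a very general form. A *homogeneous circuit* has inputs $y_0,\dots,y_n$ of degree one. Each gate is a product of two earlier nodes, or a $K$-linear combination of two earlier nodes of the same formal degree. The degrees may be exponential in the size.

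**Theorem 4.1.** *Deciding whether the outputs of a homogeneous circuit have a common nontrivial zero in $K^{n+1}$ reduces to $\mathrm{H^2N}_K$ in polynomial time.*

Homogenizing the gate equations directly would create spurious solutions at infinity. We instead place each stage of the computation in its own projective space. We then join these spaces using the classical fact that polynomial multiplication is a bilinear map without zero divisors.

*Proof. Step 1: a system in a product of projective spaces.* Let $h_1,\dots,h_s$ be the gates, with $s\geq1$, and note that $\deg h_i\le2^i$. Put $V_0(y)=y$. For $1\le i\le s$, let $V_i(y)$ be the vector with entries
$$V_i(y)_{j,h}=h(y)\,y_j^{\,2^i-\deg h},\qquad 0\le j\le n,\quad h\in\{1,y_0,\dots,y_n,h_1,\dots,h_i\}.$$
The entries with $h=1$ show that $V_i(y)\ne0$ when $y\ne0$.

We have $V_{i+1}=Q_i(V_i)$ for an explicit tuple $Q_i$ of quadratic forms. This is clear for $i=0$. For $i\ge1$, multiply each old entry $(j,h)$ by the entry $(j,1)$. For a new product gate $hh'$, multiply the entries $(j,h)$ and $(j,h')$. For a new linear combination, take that combination of the entries and multiply it by $(j,1)$.

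Consider the following conditions on *nonzero* vectors $u_0,\dots,u_s$:
$$u_{i+1}\wedge Q_i(u_i)=0\quad(0\le i<s),\qquad (u_s)_{j,f}=0\quad\text{for all $j$ and all outputs }f.\tag{4.1}$$
By induction, the first group says that each $u_i$ is a nonzero multiple of $V_i(u_0)$. The second group then says that all outputs vanish at $u_0$. Each equation is homogeneous in each $u_i$ and has total degree at most three.

*Step 2: passing to one projective space.* If $u_i$ has $d_i+1$ entries, identify it with a polynomial in $X$ of degree at most $d_i$. Put $d=\sum_id_i$. Introduce matrices $M_i$ of size $(d_i+1)\times(d-d_i+1)$, indexed from zero, and set
$$\mu(M)=\sum_{a,b}M_{ab}X^{a+b}.$$
Impose three groups of homogeneous equations:

- all $2\times2$ minors of each $M_i$ vanish;
- $\mu(M_0)=\dots=\mu(M_s)$;
- each equation of (4.1) holds whenever each vector $u_i$ occurring in it is replaced by any column of $M_i$.

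In a solution, $M_i=u_iw_i^T$ for some vectors $u_i,w_i$, and $\mu(M_i)=u_i(X)w_i(X)$. Thus $\mu(M_i)=0$ only if $M_i=0$, and in a nontrivial solution *every* $M_i$ is nonzero. Choosing nonzero columns gives a solution of (4.1).

Conversely, given a solution of (4.1), take $w_i(X)=\prod_{i'\ne i}u_{i'}(X)$ and $M_i=u_iw_i^T$. All three groups of equations then hold.

*Step 3: passing to quadratic forms.* We now have polynomially many forms of degree at most three in a vector $\zeta$ of variables. Multiply each by all monomials of complementary degree to obtain quartic forms with the same nontrivial zeros.

Introduce a symmetric matrix $W$ of variables whose $2\times2$ minors are required to vanish. Its nonzero values are exactly the matrices $\lambda\zeta\zeta^T$ with $\lambda\ne0$ and $\zeta\ne0$. Each quartic form in $\zeta$ can be written as a quadratic form in the entries of $\zeta\zeta^T$. Replacing this matrix by $W$ gives the required instance. ∎

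Following Isik [11], a sequence of complex projective varieties lies in $\mathrm{NP}_{\rm proj}$ if its members are projections to $\mathbb P^a$ of subvarieties of $\mathbb P^a\times\mathbb P^b$ defined by bihomogeneous circuits of polynomial size and degree. Reductions are preimages under linear maps. Let $\mathcal R_n$ be the projective variety of systems of $n^2$ quadratic forms in $n$ variables that have a common nontrivial zero.

**Corollary 4.2.** *The sequence $(\mathcal R_n)$ is $\mathrm{NP}_{\rm proj}$-complete.*

*Proof.* Membership is immediate. For hardness, let a variety be the projection to the $x$-coordinates of the common zeros of bihomogeneous forms $f(x,y)$.

Introduce an $(a+1)\times(b+1)$ matrix $Z$ of variables. For $x\neq0$, the conditions $x\wedge Z_{\cdot j}=0$ for all $j$ say that $Z=xy^T$ for some $y$. If $f$ has bidegree $(e,e')$, then
$$f(Z_{\cdot j},Z_{i\cdot})=y_j^{e}x_i^{e'}f(x,y).$$
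The left-hand sides, over all $f$, $i$, and $j$, are computed by a homogeneous circuit in $Z$ that does not involve $x$. For $y\neq0$, they all vanish exactly when all $f(x,y)$ do.

Apply the construction of Theorem 4.1 to this circuit, adding the linear conditions $x\wedge Z_{\cdot j}=0$ on $u_0=Z$ to (4.1). Each resulting quadratic form has coefficients that are either all constant or all linear forms in $x$.

Choose $n\geq a+2$ larger than both the number of variables and $a+1$ times the number of forms. Add new variables, each with the equation that its square vanishes, until there are $n$ variables. Replace every form with constant coefficients by its $a+1$ multiples by $x_0,\dots,x_a$. There are now at most $n+n(a+1)\le n^2$ forms, and we pad with zero forms.

The system depends linearly on $x$ and is nonzero for $x\neq0$. It lies in $\mathcal R_n$ exactly when $x$ lies in the given variety. ∎

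Overdetermined systems are necessary in Corollary 4.2. The square resultant defines a hypersurface, and a linear preimage of a hypersurface cannot be a single point of $\mathbb P^2$.

## 5. Future research directions and open problems

Two questions remain about the extent of the negative answer.

**Open problem 1.** Is $\mathrm{H^2N}_K$ hard for $\mathrm{NP}_K$ under Turing reductions with polynomially many queries? Our argument uses a separate slack variable for each forced change of answer. It therefore cannot handle more queries than there are input coordinates.

**Open problem 2.** Does $\mathrm P_K\ne\mathrm{NP}_K$ alone imply that $\mathrm{H^2N}_K$ is not complete? The annihilators of Theorem 2.1 may have many extraneous zeros, and we do not know how to turn them into a worst-case decision procedure.
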